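\documentclass{amsart}
\usepackage{amssymb, amsthm, amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\FI}{\mathrm{FI}}
\DeclareMathOperator{\ini}{in}

\title{Noetherianity of tensors under merging of indices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A tensor indexed by $S^d$ can be pushed forward along a surjection $S \to T$ by adding the entries in each fibre. We prove that tensors of any fixed order, over any commutative Noetherian ring, are Noetherian up to radical with respect to this operation alone. This strengthens Draisma's theorem on polynomial functors and the tensor restriction theorem over finite fields, both of which use all linear substitutions. Over a finite field we also prove that finitely generated representations of the category of tensors and mergers are Noetherian, which was known in order one. As an application, every Zariski closed property inherited by mergers and principal subtensors is decided by principal subtensors of bounded size. The proof is an induction on degree, using shift operators on an ultraproduct.
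\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Gan and Li \cite{GL} showed that Noetherianity of representations follows formally from a well behaved shift functor whose derivative lowers degrees. Their hypotheses force polynomial growth, and they ask about categories outside that range. One of these is $\mathrm{FIM}$, whose representations are modules over a twisted commutative algebra generated in degree two. Behind the question lies a basic problem of representation stability: which finiteness theorems survive when one passes from data attached to points to data attached to pairs, triples, and so on?

For data attached to points, combinatorial operations are enough. Injections suffice for polynomial rings and for $\FI$-modules \cite{Co, CEFN}. Surjections suffice for finite sets, also with weights in a finite abelian group \cite{SS1, SS2}.

For tensors of higher order, the general theorems use all linear substitutions. Draisma \cite{D2} proved that polynomial functors over an infinite field are Noetherian as topological spaces. Bik, Danelon and Draisma \cite{BDD} extended this to base rings with Noetherian spectrum. Blatter, Draisma and Rupniewski \cite{BDR} proved that tensors over a finite field are well-quasi-ordered by restriction. Noetherianity for arbitrary ideals holds in some cases of order two in characteristic zero \cite{NSS}, and fails in characteristic two \cite{Ga}. Injections do not suffice even topologically, because no cycle is an induced subgraph of a longer cycle.

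We show that surjections do suffice, in every order and every characteristic. We apply the principle that a derivative lowers degrees to the tensors rather than to the modules.

\subsection{Notation and terminologies}

Let $k$ be a commutative Noetherian ring, and fix integers $d, r \geqslant 1$. Index sets are finite and nonempty, and $[m] = \{1, \ldots, m\}$. A \emph{tensor} on $S$ over a field $K$ is a function $\mu: S^d \to K^r$. For $Y \subseteq S^d$ we put $\mu(Y) = \sum_{s \in Y} \mu(s)$. Let
\[
A(S) = k[X_{s,l} \mid s \in S^d, \ 1 \leqslant l \leqslant r], \qquad A(m) = A([m]).
\]
When $K$ is a $k$-algebra, an element $\Phi \in A(S)$ has a value $\Phi(\mu) \in K$.

A quasi-order is a \emph{well-quasi-order} if every infinite sequence has terms $a_i \leqslant a_j$ with $i < j$. In that case every sequence has an infinite ascending subsequence, and every upward closed set is generated by finitely many elements. Finite products of well-quasi-orders are well-quasi-orders. By Higman's lemma \cite{H}, words in a finite alphabet are well-quasi-ordered by the relation of being a (not necessarily consecutive) subword.

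\subsection{Mergers}

\begin{definition}
Let $f: S \to T$ be a surjection. The \emph{merger} of a tensor $\mu$ on $S$ along $f$ is the tensor
\[
(f_* \mu)(t_1, \ldots, t_d) = \mu \big( f^{-1}(t_1) \times \cdots \times f^{-1}(t_d) \big).
\]
We write $f^*: A(T) \to A(S)$ for the corresponding linear substitution, so that $(f^* \Phi)(\mu) = \Phi(f_* \mu)$. A surjection $f: [m] \to [n]$ is \emph{rigid} if
\[
\min f^{-1}(1) < \min f^{-1}(2) < \cdots < \min f^{-1}(n).
\]
\end{definition}

Merging is identification of variables in a polynomial, of vertices in a weighted hypergraph, or of categories in a contingency table.

\begin{definition}
A \emph{stable ideal} is a family of ideals $I(m) \subseteq A(m)$ such that $f^* I(n) \subseteq I(m)$ for every rigid surjection $f: [m] \to [n]$. It is \emph{radical} if every $I(m)$ is.
\end{definition}

\begin{definition}
The category $\T_q$ has as objects the pairs $(S, \mu)$, where $\mu$ is a tensor on $S$ over $\F_q$. A morphism $(T, \nu) \to (S, \mu)$ is a surjection $f: S \to T$ with $f_* \mu = \nu$. A \emph{$\T_q$-module} is a functor from $\T_q$ to $k$-modules.
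\end{definition}

\subsection{The inductive machinery}

Given an infinite sequence of tensors, we want to show that one of them is a limit of mergers of the later ones. There are four steps.

\medskip

\textit{Step 1:} We pass to an ultraproduct of the sequence. The entries of its mergers are polynomial functions of degree at most $d$ of the fibres.

\medskip

\textit{Step 2:} We use shift operators to show that functions of degree $e$ generate a free module over the algebra generated by the functions of lower degree. Their relations are generated by monic relations that involve at most $e$ fibres.

\medskip

\textit{Step 3:} We descend on $e$. At each stage finitely many relations suffice, whatever the number of fibres, and their coefficients supply finitely many functions of lower degree.

\medskip

\textit{Step 4:} The resulting finite list of relations holds in almost every tensor of the sequence. Since the relations are monic, their consequences specialize to these tensors.

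\subsection{Main results}

\begin{theorem}[Noetherianity up to radical] \label{radical}
Every ascending chain of radical stable ideals stabilizes. Consequently, every radical stable ideal is the radical of a stable ideal generated by finitely many polynomials.
\end{theorem}

\begin{remark}
Many more closed sets are stable under mergers than under linear maps. Examples are the tensors with at most $n$ nonzero entries, the diagonal tensors, the tensors with entries in a given finite subfield, and the closures of sums of these with tensors of bounded rank.

The word ``radical'' cannot be dropped in general. Indeed, the infinite chain of ideals on skew-symmetric matrices in characteristic two constructed in \cite{Ga} pulls back to an infinite chain of stable ideals.
\end{remark}

Over a finite field we obtain a theorem about arbitrary submodules.

\begin{theorem}[Noetherianity of representations] \label{modules}
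Every finitely generated $\T_q$-module is Noetherian.
\end{theorem}

\begin{remark}
For $d = 1$ this is due to Sam and Snowden \cite[Theorem 5.1.2]{SS2}, who allow weights in any finite abelian group. The field must be finite. Over an infinite field, the one-point object of weight zero maps to infinitely many non-isomorphic two-point objects, so the projective module it generates is not Noetherian.
\end{remark}

Both results follow from the next one, in which the indices are ordered and labelled.

\begin{theorem}[Inductive machinery] \label{machine}
Let $\Sigma$ be a finite set. For each $j \geqslant 1$, let $K_j$ be a field which is a $k$-algebra, let $\mu^j$ be a tensor on $[m_j]$ over $K_j$, and let $w^j: [m_j] \to \Sigma$ be a word. Then there is an index $i$ with the following property. Suppose that $\Phi \in A(m_i)$ satisfies $\Phi(f_* \mu^j) = 0$ for all $j > i$ and all rigid surjections $f: [m_j] \to [m_i]$ with $w^j = w^i \circ f$. Then $\Phi(\mu^i) = 0$.
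\end{theorem}

\begin{remark}
Several ingredients have predecessors. Erman, Sam and Snowden \cite{ESS} used derivations to prove that ultraproducts of polynomial rings are polynomial rings, and Lemma \ref{free} is a counterpart for difference operators. Step 3 is modelled on the regularization procedures of Ananyan and Hochster \cite{AH} and of Green and Tao \cite{GT}. The passage from rigid surjections to modules is the Gr\"obner method of Sam and Snowden \cite{SS1}. The proof of Theorem \ref{machine} does not use the theorems of \cite{BDD, BDR, D2}.
\end{remark}

\subsection{Applications}

\subsubsection{Polynomial functors.}
A surjection $S \to T$ induces a linear map $K^S \to K^T$ on basis vectors. A functor $Q$ on vector spaces therefore gives a functor $S \mapsto Q(K^S)$.

\begin{corollary} \label{functors}
Let $K$ be a field and let $Q$ be a subquotient of a finite direct sum of tensor power functors. Families of Zariski closed subsets $Z(S) \subseteq Q(K^S)$ that are preserved by all surjections satisfy the descending chain condition.
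\end{corollary}

\begin{proof}
Write $Q = Q'/Q''$ with $Q'$ contained in a sum of $r$ tensor powers of orders at most $d$. Summing over the surplus indices makes this sum a quotient of $(K^r)^{S^d}$, naturally in $S$. Take the preimages of the sets $Z(S)$, first in $Q'(K^S)$ and then in $(K^r)^{S^d}$, and apply Theorem \ref{radical} to their ideals.
\end{proof}

The hypothesis on $Q$ holds for strict polynomial functors of finite length \cite{FS} and for polynomial generic representations over a finite field \cite{K}. Families preserved by all linear maps thus give the main theorems of \cite{D2} and \cite{BDR}.

\subsubsection{Principal subtensors.}
A \emph{principal subtensor} of $\mu$ is its restriction to $T^d$ for some $T \subseteq S$.

\begin{corollary} \label{subtensors}
Let $K$ be a field. Consider a Zariski closed property of tensors over $K$ that is inherited by mergers and by principal subtensors. There is an integer $m$ such that a tensor has the property whenever all its principal subtensors on at most $m$ indices do.
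\end{corollary}

The proof and an example are in Section \ref{last}.

\subsubsection{Minors of polynomials.}

\begin{corollary} \label{wqo}
Let $\mu^j$ be tensors on $[m_j]$ over $\F_q$ and let $w^j: [m_j] \to \Sigma$ be words in a finite alphabet. There are $i < j$ and a rigid surjection $f: [m_j] \to [m_i]$ with $f_* \mu^j = \mu^i$ and $w^j = w^i \circ f$. In particular, polynomials of degree at most $d$ over $\F_q$ are well-quasi-ordered by identification and renaming of variables.
\end{corollary}

\begin{proof}
Apply Theorem \ref{machine} with $k = K_j = \F_q$, and take for $\Phi$ a polynomial representing the indicator function of $\mu^i$. For the last statement, lift the polynomials to tensors as in Corollary \ref{functors}.
\end{proof}

Without a degree bound there are infinite antichains, even among Boolean functions \cite{P}. Over $\F_2$ the order corresponds to the hypergraph minors studied in \cite{BCP}.

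\subsubsection{Bounded torsion.}
For a tensor $\mu$ on $S$ over $\F_q$, let $\Pi(\mu)$ be the poset of nonempty proper subsets $B \subset S$ with $\mu(B^d) = 0$. An example is the poset of nonempty proper vertex sets of a graph that span an even number of edges.

\begin{corollary}
For each $n$ there is a positive integer, depending only on $n, d, r, q$, that annihilates the torsion subgroup of $H_n(\Pi(\mu); \mathbb{Z})$ for every $\mu$.
\end{corollary}

\begin{proof}
Taking preimages of subsets makes the chain complex of $\Pi(\mu)$ a complex of $\T_q$-modules. An $n$-simplex is encoded by a map $S \to \{0, \ldots, n+1\}$. So the $n$-chains form a submodule of one of the modules $M_\Sigma$ shown to be Noetherian in the proof of Theorem \ref{modules}. The torsion submodule of $H_n$ is therefore finitely generated.
\end{proof}

\subsection{Further problems}

We do not know whether Theorem \ref{radical} holds for all stable ideals when $k = \mathbb{Q}$. That would imply the Noetherianity of finitely generated twisted commutative algebras over $\mathbb{Q}$, which this paper does not settle. Our proof also gives no bounds. It would be interesting to estimate the integer $m$ in Corollary \ref{subtensors}, and the growth of the homological degrees of $\T_q$-modules.

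\section{Preliminaries}

Fix the data of Theorem \ref{machine} and a nonprincipal ultrafilter on the set of indices $j$. The words ``almost all'' refer to this ultrafilter. Let $\K$ be the ultraproduct of the fields $K_j$. In this section and the next, and in the proof of Theorem \ref{machine}, $S$ denotes the ultraproduct of the ordered sets $[m_j]$. Its elements are called \emph{positions}. For each $s \in S$ we fix a representing sequence $(s^j)$.

The words $w^j$ induce a map $w: S \to \Sigma$, and $w(s)$ is the \emph{letter} of $s$. After shrinking $\Sigma$, we may assume that $w$ and almost all $w^j$ have image $\Sigma$. We use \L o\'s's theorem without further comment.

\subsection{Leftmost positions}

Each letter has a first occurrence in $S$. If it occurs after a given position, it has a first occurrence after that position. Hence every finite nonempty subword $u$ of $w$ has a leftmost occurrence, whose last position we call $\gamma(u)$. Let $\Omega \subseteq S$ be the set of all $\gamma(u)$. It contains the first occurrence of each letter, and it is closed under passing to the next occurrence of any letter.

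\begin{lemma}
The set $\Omega$ is well-ordered.
\end{lemma}

\begin{proof}
If $u$ is a subword of $u'$, then $\gamma(u) \leqslant \gamma(u')$. An infinite strictly decreasing sequence in $\Omega$ would therefore contradict Higman's lemma.
\end{proof}

Write $\beta \preceq \alpha$ if $\beta \leqslant \alpha$ and $w(\beta) = w(\alpha)$, and extend this relation coordinatewise to tuples. It is a well-quasi-order on each $\Omega^n$. Put $S_\alpha = \{ s \in S \mid \alpha \preceq s \}$.

\begin{lemma} \label{embedding}
Let $\Omega_0 \subseteq \Omega$ and $E \subseteq S$ be finite. For almost all $i$ there is a strictly increasing map $\pi: [m_i] \to \Omega$ with $w \circ \pi = w^i$ such that
\[
\pi(\beta^i) = \beta \ \text{ for } \beta \in \Omega_0, \qquad \pi(s^i) \leqslant s \ \text{ for } s \in E.
\]
\end{lemma}

\begin{proof}
The points of $\Omega_0 \cup E$ cut the rest of $S$ into finitely many intervals. For almost all $i$, their $i$-th components have the same order and letters, and cut $[m_i]$ into corresponding intervals.

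Consider one interval of $S$. The finite words that are not subwords of it form an upward closed set, which has finitely many minimal elements by Higman's lemma. For almost all $i$, none of these is a subword of the corresponding interval of $w^i$. That interval of $w^i$ is then a subword of the given interval of $w$. So for almost all $i$ there is a strictly increasing, letter-preserving map $\pi_0: [m_i] \to S$ with $\pi_0(s^i) = s$ for all $s \in \Omega_0 \cup E$.

Define $\pi$ recursively. If $p = \beta^i$ with $\beta \in \Omega_0$, put $\pi(p) = \beta$. Otherwise let $\pi(p)$ be the first position with letter $w^i(p)$ after $\pi(p-1)$, or the first position with that letter when $p = 1$. By induction, $\pi(p)$ exists, lies in $\Omega$, and satisfies $\pi(p-1) < \pi(p) \leqslant \pi_0(p)$.
\end{proof}

\subsection{Polynomial functions}

Let $P$ be a finite ordered set of \emph{colours}. A \emph{configuration} is a family $x = (x_p)_{p \in P}$ of pairwise disjoint finite subsets of $S$. We view it as a finite set of coloured positions. This gives a meaning to $|x|$, to $y \subseteq x$, to unions of disjoint configurations, and to the deletion $x \setminus D$ of a set $D$ of positions. For $I \subseteq P$, let $x_I$ be the part of $x$ with colours in $I$. We identify $I$ with $[|I|]$ in increasing order. The same definitions apply to $[m_j]$ in place of $S$, and a configuration $x$ in $S$ determines configurations $x^j$ for almost all $j$.

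By M\"obius inversion, a function $\theta$ on configurations has a unique expansion
\[
\theta(x) = \sum_{y \subseteq x} \hat\theta(y).
\]
It has \emph{degree at most $e$} if $\hat\theta(y) = 0$ whenever $|y| > e$. Let $\chi_y$ be the indicator function of the condition $y \subseteq x$. Since $\chi_y \chi_{y'}$ is $\chi_{y \cup y'}$ or zero, the degree of a product is at most the sum of the degrees.

\begin{definition}
A \emph{polynomial of degree at most $e$} is a $\K$-valued function $x \mapsto (\theta^j(x^j))_j$, where each $\theta^j$ is a $K_j$-valued function of degree at most $e$ on configurations in $[m_j]$. It is \emph{reduced} if the $\theta^j$ vanish whenever some colour is unused.
\end{definition}

Group the terms of the expansion by the set of colours that $y$ uses. This writes a polynomial of degree at most $e$ as a constant plus a sum of terms $\theta_I(x_I)$ with $1 \leqslant |I| \leqslant e$. The \emph{components} $\theta_I$ are reduced polynomials of degree at most $e$.

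For $\alpha \in \Omega^P$ define the \emph{box}
\[
\X(\alpha) = \{ x \mid x_p \subseteq S_{\alpha_p} \text{ for all } p \in P \}.
\]
It is closed under taking subconfigurations, so expansions and degrees make sense for functions on it. For $e \geqslant 2$, let $\A_e(\alpha)$ be the $\K$-algebra of functions on $\X(\alpha)$ generated by the polynomials of degree less than $e$. It contains every $\chi_y$, as $\chi_y$ is a product of polynomials of degree one.

Let $D \subseteq S$ be finite and let $z \in \X(\alpha)$ have all its positions in $D$. The \emph{shift} $\tau_{D,z}$ is the algebra endomorphism of the functions on $\X(\alpha)$ given by
\[
(\tau_{D,z} \theta)(x) = \theta \big( (x \setminus D) \cup z \big).
\]

\begin{lemma} \label{shift}
Let $e \geqslant 2$ and $\A = \A_e(\alpha)$.
\begin{enumerate}
\item Every shift $\tau$ preserves $\A$, and $\tau \theta - \theta \in \A$ for every polynomial $\theta$ of degree at most $e$.
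\item The only ideals of $\A$ preserved by all shifts are $0$ and $\A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1): For a configuration $y$ with positions in $D$, put
\[
(\partial_y \theta)(x) = \sum_{y' \subseteq x \setminus D} \hat\theta(y \cup y').
\]
If $\theta$ is a polynomial of degree at most $n$, then $\partial_y \theta$ is a polynomial of degree at most $n - |y|$. We have finite sums
\[
\theta = \sum_y \chi_y \, \partial_y \theta, \qquad \tau_{D,z} \theta = \sum_{y \subseteq z} \partial_y \theta.
\]
So shifts do not raise the degree of a polynomial, and hence preserve $\A$. In the difference of the two sums the terms with $y = \emptyset$ cancel. If $n \leqslant e$, the other terms lie in $\A$.

(2): A nonzero $a \in \A$ has finite degree. Choose $y \in \X(\alpha)$ of maximal size with $\hat a(y) \neq 0$, and let $D$ be its set of positions. Then
\[
\sum_{z \subseteq y} (-1)^{|y| - |z|} \, \tau_{D,z} a = \partial_y a = \hat a(y),
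\]
which is a nonzero constant.
\end{proof}

\section{A recursive construction}

\subsection{Relations in one degree}

Fix $e \geqslant 2$ and a box $\X(\alpha)$, and write $\A = \A_e(\alpha)$. Let $F$ be a finite list of polynomials of degree at most $e$, and let $t$ be a corresponding list of variables. Let $\rr \subseteq \A[t]$ be the ideal of all $\psi$ such that $\psi(F) = 0$ on $\X(\alpha)$. Let $\hh \subseteq \K[t]$ be the image of $\rr$ when the coefficients are evaluated at the empty configuration.

Fix a monomial order. A monomial is \emph{reducible} if it is the leading monomial of a monic element of $\rr$, and is \emph{standard} otherwise.

\begin{lemma} \label{free}
The standard monomials form a basis of $\A[t]/\rr$ over $\A$. The reducible monomials span the initial ideal $\ini(\hh)$.
\end{lemma}

\begin{proof}
The standard monomials span, by division. For a monomial $t^u$, consider the ideal of all $a \in \A$ such that $\rr$ contains an element $a t^u + (\text{lower terms})$.

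Let $\tau$ be a shift. By Lemma \ref{shift}(1) we have $\tau F = F + b$, where $b$ has entries in $\A$. Letting $\tau$ act on coefficients, we get
\begin{equation} \label{translate}
\psi \in \rr \quad \Longrightarrow \quad (\tau \psi)(t + b) \in \rr.
\end{equation}
Translating the variables changes a monomial only by its proper divisors. So our ideal is preserved by all shifts, and it is $0$ or $\A$ by Lemma \ref{shift}(2). Thus no nonzero element of $\rr$ has a standard leading monomial, which proves independence.

It follows that the standard monomials form a basis of $\K[t]/\hh$. Modulo $\hh$, each reducible monomial is a combination of smaller standard ones. This gives the second statement.
\end{proof}

Now suppose that for each nonempty $I \subseteq P$ we have a finite, possibly empty, list $F_I$ of reduced polynomials of degree at most $e$ in the colours $I$. Give it variables $t_I$ and a monomial order. The preceding definitions, applied to $F_I$ on the box $\X(\alpha_I)$, give an ideal $\hh_I$ and a set of standard monomials in $t_I$. Let $F$ be the concatenation of the lists $x \mapsto F_I(x_I)$ on $\X(\alpha)$.

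\begin{lemma} \label{product}
The products $\prod_I t_I^{u_I}$ in which every factor is standard on $\X(\alpha_I)$ are linearly independent over $\A$ in $\A[t]/\rr$.
\end{lemma}

\begin{proof}
It suffices to show that $\hh$ is generated by the $\hh_I$. Indeed, for a block order the standard monomials of $\hh$ are then exactly these products, and Lemma \ref{free} applies.

For a commutative $\K$-algebra $R$, let $H(R)$ be the set of zeros of $\hh$ with coordinates in $R$. It contains $0$ because $F(\emptyset) = 0$.

\textit{The set $H(R)$ is a group under addition.} Let $\psi \in \rr$, and let $\psi_z \in \K[t]$ be obtained by evaluating its coefficients at $z \in \X(\alpha)$. Apply \eqref{translate} to $\tau_{D,z}$, where $D$ is the set of positions of $z$, and evaluate at the empty configuration. This gives $\psi_z(t + F(z)) \in \hh$ for every $z$.

Choose a basis $(c)$ of $\K[t]/\hh$. With a second list of variables $t'$, write
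\[
\psi(t + t') = \sum_c \psi^{c}(t') \, c \quad \text{ in } \A[t'] \otimes_{\K} \K[t]/\hh.
\]
What we have just shown says that every $\psi^c$ lies in $\rr$. Evaluating the coefficients at $\emptyset$, we find that $\psi_\emptyset(t + t')$ lies in the ideal generated by $\hh(t)$ and $\hh(t')$. Hence $H(R)$ is closed under addition.

For $\phi \in \hh$ and $h \in H(R)$, the function $n \mapsto \phi(nh)$ on $\mathbb{Z}$ is killed by a power of the difference operator and vanishes for $n \geqslant 0$. It therefore vanishes at $n = -1$, so $-h \in H(R)$.

\textit{The group splits into blocks.} For $J \subseteq P$, pulling back along $x \mapsto x_J$ preserves $\A$ and commutes with evaluation at $\emptyset$. It fixes $F_I$ if $I \subseteq J$. It kills $F_I$ otherwise, because $F_I$ is reduced. So $H(R)$ is preserved by the projection $\rho_J$ onto the blocks indexed by the subsets of $J$. It is then preserved by
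\[
\sum_{J \subseteq I} (-1)^{|I| - |J|} \rho_J,
\]
which is the projection onto the single block $I$. Thus a point lies in $H(R)$ exactly when each of its block projections does. Since $R$ is arbitrary, $\hh$ is generated by the ideals $\hh \cap \K[t_I]$.

\textit{We have $\hh \cap \K[t_I] = \hh_I$.} Pulling back relations along $x \mapsto x_I$ shows that $\hh_I \subseteq \hh \cap \K[t_I]$. For the converse, use a block order in which $t_I$ is the smallest block. By Lemma \ref{free}, the leading monomial of a nonzero element of $\hh \cap \K[t_I]$ is the leading monomial of a monic $\psi \in \rr$. By the choice of order, $\psi \in \A[t_I]$. Restricting $\psi$ to configurations with colours in $I$ shows that this monomial lies in $\ini(\hh_I)$. The two ideals have the same initial ideal, so they are equal.
\end{proof}

\subsection{Descent on the degree} \label{descent}

Consider the sums
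\begin{equation} \label{basic}
\mu^j(Y_1 \times \cdots \times Y_d)
\end{equation}
in which each $Y_l$ is either the set of all positions in $[m_j]$ with a given letter, or one of the sets $x_1, \ldots, x_n$ of a configuration. Require every colour in $[n]$ to occur. For $1 \leqslant n \leqslant d$, the coordinates of these sums give a finite list $\Theta_{d,n}$ of reduced polynomials of degree at most $d$. For $n = 0$ they give finitely many elements of $\K$, which we call the \emph{basic constants}.

We define finite lists $\Theta_{e,n}$, for $1 \leqslant n \leqslant e \leqslant d$, by descending recursion on $e$. Each consists of reduced polynomials of degree at most $e$ in $n$ colours, and we fix a monomial order for each.

Suppose that $e \geqslant 2$ and that the $\Theta_{e,n}$ are given. For each $n$, consider the pairs $(\alpha, t^u)$ such that $\alpha \in \Omega^n$ and $t^u$ is reducible for $\Theta_{e,n}$ on $\X(\alpha)$. This set is upward closed for $\preceq$ and divisibility, so it has finitely many minimal elements. For each minimal pair $(\beta, t^u)$, choose a monic relation on $\X(\beta)$ with leading monomial $t^u$. Call it a \emph{basic relation of level $e$ and type $\beta$}.

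The coefficients of these relations are polynomial expressions over $\K$ in finitely many polynomials of degree less than $e$. Let the lists $\Theta_{e-1,n}$ consist of the components of those polynomials.

Given a colour set $P$, introduce a \emph{variable of level $e$} for each nonempty $I \subseteq P$ with $|I| \leqslant e$ and each $\theta \in \Theta_{e,|I|}$. Its value at a configuration $x$ is $\theta(x_I)$. From now on $t$ denotes all these variables, and $t(x)$ denotes their values. A basic relation of level $e$ is now a polynomial over $\K$ in variables of levels $e$ and $e-1$, monic in those of level $e$.

Let $C$ be a subring of $\K$ containing the coefficients of all basic relations. For $\alpha \in \Omega^P$, let $\bb(\alpha) \subseteq C[t]$ be the ideal generated by the basic relations of all types $\beta$, written in the colours of all $I \subseteq P$ with $\beta \preceq \alpha_I$. Its elements vanish on $\X(\alpha)$.

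\begin{lemma} \label{reduction}
Let $x^\circ \in \X(\alpha)$ and $\X^\circ = \{ x \in \X(\alpha) \mid x \supseteq x^\circ \}$. The ideal of all elements of $C[t]$ that vanish on $\X^\circ$ is generated by $\bb(\alpha)$ and those of its elements that involve only variables of level one.
\end{lemma}

\begin{proof}
Let $\Psi$ vanish on $\X^\circ$. We induct on the highest level $e$ occurring in $\Psi$, and may assume $e \geqslant 2$. Divide $\Psi$ by the generators of $\bb(\alpha)$ of level $e$. They are monic, so the division takes place over $C$.

The remainder has the form $\sum_u a_u t^u$. Here each $t^u$ is a product of standard monomials of level $e$, as in Lemma \ref{product}, and each $a_u \in C[t]$ involves only lower levels. The functions $\chi_{x^\circ} a_u$ lie in $\A_e(\alpha)$, and $\sum_u \chi_{x^\circ} a_u t^u$ vanishes on all of $\X(\alpha)$. By Lemma \ref{product}, every $a_u$ vanishes on $\X^\circ$. The induction hypothesis applies to the $a_u$.
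\end{proof}

\subsection{Level one} \label{one}

Reduced polynomials of degree at most one are additive. So there is a map $\lambda: S \to \K^{n_1}$, an ultraproduct of maps $\lambda^j$, such that the variables of level one and colour $p$ take the value
\[
\lambda(x_p) = \sum_{s \in x_p} \lambda(s).
\]
Closures below are taken in the Zariski topology on powers of $\K$. For $\alpha \in \Omega$ put
\[
Y_\alpha = \bigcap_{D \text{ finite}} \overline{\lambda(S_\alpha \setminus D)},
\]
and let $G_\alpha$ be the additive group generated by $Y_\alpha$. The topology is Noetherian, so the intersection is attained at some finite set $D_\alpha$.

Among the elements of $\Omega$ with a fixed letter, which are well-ordered, $Y_\alpha$ decreases as $\alpha$ increases. It therefore takes finitely many values. Hence there is a finite set $\Omega_1 \subseteq \Omega$ such that every $\alpha \in \Omega$ has some $\beta \in \Omega_1$ with $\beta \preceq \alpha$ and $Y_\beta = Y_\alpha$. This set necessarily contains the first occurrence of each letter. Put $E = \bigcup_{\beta \in \Omega_1} D_\beta$. Then
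\begin{equation} \label{abundant}
\lambda(S_\beta \setminus E) \subseteq Y_\beta \quad \text{ for } \beta \in \Omega_1.
\end{equation}

\begin{lemma} \label{cosets}
With the notation of Lemma \ref{reduction}, the closure $Z$ of the set $\{ (\lambda(x_p))_{p \in P} \mid x \in \X^\circ \}$ contains $\prod_p \big( \lambda(x^\circ_p) + G_{\alpha_p} \big)$.
\end{lemma}

\begin{proof}
To any $x \in \X^\circ$ we may add, in colour $p$, any position of $S_{\alpha_p}$ outside the finite set that $x$ uses. Hence $Z$ is preserved by translating the $p$-th factor by any $y \in Y_{\alpha_p}$.

If $\phi$ vanishes on $Z$ and $v \in Z$, then $\phi$ vanishes at the translate of $v$ by $ny$ for all $n \geqslant 0$. As in the proof of Lemma \ref{product}, it also vanishes for $n = -1$. So $Z$ is preserved by all of $G_{\alpha_p}$ in the $p$-th factor.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{machine}]
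Carry out the constructions of Sections \ref{descent} and \ref{one}. For each $\beta \in \Omega_1$, choose a finite monic Gr\"obner basis $\Gamma_\beta$ of the ideal of $Y_\beta$. Let $C \subseteq \K$ be the $k$-algebra generated by the basic constants, the coefficients of the basic relations and of the $\Gamma_\beta$, and the coordinates of $\lambda(s)$ for $s \in E$. Let $\Omega_0$ be the finite set consisting of $\Omega_1$, of $E \cap \Omega$, and of the entries of the types of all basic relations.

\medskip

\textit{The choice of $i$.} The algebra $C$ is finitely presented, because $k$ is Noetherian. So for almost all $i$ there is a $k$-algebra homomorphism $\sigma: C \to K_i$ sending each listed generator to its $i$-th component. For almost all $i$ the following also hold.
\begin{enumerate}
\item The conclusion of Lemma \ref{embedding} holds for $\Omega_0$ and $E$. The map $s \mapsto s^i$ is injective on $\Omega_0 \cup E$ and preserves order, letters, and first occurrences of letters.
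\item Let $\psi$ be a basic relation of type $\beta \in \Omega^n$. Then $\sigma(\psi)$ vanishes at every configuration $(\{p_1\}, \ldots, \{p_n\})$ in $[m_i]$ such that $p_l \geqslant \beta_l^i$ and $w^i(p_l) = w(\beta_l)$ for all $l$.
\item Let $\beta \in \Omega_1$. Then $\sigma(\Gamma_\beta)$ vanishes at $\lambda^i(p)$ for every $p \geqslant \beta^i$ with letter $w(\beta)$ that is not of the form $s^i$ with $s \in E$.
\end{enumerate}
Indeed, (2) and (3) are finitely many first order statements, and they are true in the ultraproduct by construction and by \eqref{abundant}.

Fix such an $i$, and let $\pi$ be the map given by Lemma \ref{embedding}. Take $P = [m_i]$ as the set of colours, and view $\pi$ as an element of $\Omega^P$. Since $\pi$ is strictly increasing,
\begin{equation} \label{order}
\beta \in \Omega_0 \ \text{ and } \ \beta \preceq \pi(p) \quad \Longrightarrow \quad \beta^i \leqslant p \ \text{ and } \ w^i(p) = w(\beta).
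\end{equation}

Call a colour \emph{exceptional} if it equals $s^i$ for some $s \in E$. Define $x^\circ_p = \{ \pi(p), s \}$ if $p = s^i$ is exceptional, and $x^\circ_p = \{ \pi(p) \}$ otherwise. Since $E \cap \Omega \subseteq \Omega_0$, we have
\begin{equation} \label{pivot}
\pi(p) = s \in E \quad \Longrightarrow \quad p = s^i.
\end{equation}
So the sets $x^\circ_p$ are pairwise disjoint. Also $\pi(s^i) \preceq s$ for $s \in E$, so $x^\circ \in \X(\pi)$. Let $\X^\circ$ be as in Lemma \ref{reduction}.

\medskip

\textit{Configurations give mergers.} A configuration $x$ in $[m_j]$ with colours in $P$ defines a map $f_x: [m_j] \to P$. It sends $x_p$ to $p$, and sends any other position to the first occurrence in $w^i$ of its letter.

Let $x \in \X^\circ$. For almost all $j$, the map $f_{x^j}$ satisfies $w^j = w^i \circ f_{x^j}$, and the least element of its fibre over $p$ is $\pi(p)^j$. When $p$ is the first occurrence of its letter, this holds because $\pi(p)$ is the first occurrence of that letter in $S$. Thus $f_{x^j}$ is a rigid surjection.

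Suppose that each $x_p$ consists of positions with letter $w^i(p)$. Then the indicator function of a fibre of $f_x$ is an integer combination of the indicator functions of the letter classes and of the sets $x_p$. The coefficients depend only on $w^i$. Therefore the entries of $(f_x)_* \mu^j$ are fixed integer combinations of the sums \eqref{basic}.

Let $\Phi \in A(m_i)$ be as in the theorem. Substituting these combinations into $\Phi$ gives $\Psi \in C[t]$. By the hypothesis on $\Phi$, the polynomial $\Psi$ vanishes on $\X^\circ$.

Let $\xi$ be the configuration in $[m_i]$ with $\xi_p = \{p\}$, and let $t(\xi)$ be the values at $\xi$ of the $i$-th components of our polynomials. Since $f_\xi$ is the identity,
\[
\Phi(\mu^i) = \sigma(\Psi)(t(\xi)).
\]

\medskip

\textit{Specialization.} By (2) and \eqref{order}, the image of $\bb(\pi)$ under $\sigma$ vanishes at $t(\xi)$. By Lemma \ref{reduction}, it remains to prove that $\sigma(a)$ vanishes at $(\lambda^i(p))_{p \in P}$ whenever $a \in C[t]$ involves only level one and vanishes on $\X^\circ$.

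We attach to each colour $p$ a set $Z_p$ and a monic Gr\"obner basis $\Gamma_p$ of its ideal, with coefficients in $C$.
\begin{itemize}
\item If $p = s^i$ is exceptional, let $Z_p = \{ \lambda(s) \}$, with its linear equations.
\item Otherwise choose $\beta \in \Omega_1$ with $\beta \preceq \pi(p)$ and $Y_\beta = Y_{\pi(p)}$. Let $Z_p = Y_\beta$ and $\Gamma_p = \Gamma_\beta$.
\end{itemize}
In both cases $\sigma(\Gamma_p)$ vanishes at $\lambda^i(p)$. In the first case this follows from the definition of $\sigma$, and in the second from (3) and \eqref{order}.

We claim that $Z_p \subseteq \lambda(x^\circ_p) + G_{\pi(p)}$. If $\pi(p) \in E$, then $x^\circ_p = \{\pi(p)\}$ and $Z_p = \{\lambda(\pi(p))\}$ by \eqref{pivot}, and the claim is clear. If $\pi(p) \notin E$, then $\lambda(\pi(p)) \in Y_{\pi(p)}$ by \eqref{abundant}. The coset is then $\lambda(s) + G_{\pi(p)}$ when $p = s^i$ is exceptional, and $G_{\pi(p)}$ otherwise. This proves the claim.

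By Lemma \ref{cosets}, $a$ vanishes on $\prod_p Z_p$. Divide $a$ by the $\Gamma_p$, working over $C$. The remainder is a combination of products of standard monomials for the sets $Z_p$. These products are linearly independent over $\K$ as functions on $\prod_p Z_p$, so the remainder is zero. Thus $a$ lies in the ideal generated over $C$ by the $\Gamma_p$, and $\sigma(a)$ vanishes at $(\lambda^i(p))_p$. We conclude that $\Phi(\mu^i) = 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{radical}]
Suppose that $I_1 \subsetneq I_2 \subsetneq \cdots$ are radical stable ideals. For each $j$, choose $m_j$ and $\Phi_j \in I_{j+1}(m_j) \setminus I_j(m_j)$. Some prime ideal of $A(m_j)$ contains $I_j(m_j)$ but not $\Phi_j$. It gives a tensor $\mu^j$ over its residue field, at which $I_j(m_j)$ vanishes and $\Phi_j$ does not.

For $j > i$ and a rigid surjection $f: [m_j] \to [m_i]$, we have $f^* \Phi_i \in I_j(m_j)$, so $\Phi_i(f_* \mu^j) = 0$. Theorem \ref{machine}, with a one-letter alphabet, gives $\Phi_i(\mu^i) = 0$ for some $i$. This is a contradiction.

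The second statement follows, because the radical of a stable ideal is stable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{modules}]
For a finite ordered set $\Sigma$, let $M_\Sigma(S, \mu)$ be the free $k$-module on the maps $S \to \Sigma$. A morphism $f$ acts by $w \mapsto w \circ f$. The projective module represented by $(T, \nu)$ is a submodule of $M_T$, and a finitely generated module is a quotient of a finite sum of such projectives. So it suffices to prove that $M_\Sigma$ is Noetherian.

Order the words $[m] \to \Sigma$ lexicographically. For a submodule $N \subseteq M_\Sigma$, let $\ini_{\mu, w}(N)$ be the ideal of all $c \in k$ such that $N([m], \mu)$ contains an element $cw + (\text{smaller words})$. Two nested submodules with the same ideals $\ini_{\mu, w}$ are equal.

If $f$ is rigid and two words first differ at $p$, then their composites with $f$ first differ at $\min f^{-1}(p)$. So rigid surjections preserve the order, and
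\[
\ini_{f_* \mu, \, w}(N) \subseteq \ini_{\mu, \, w \circ f}(N).
\]

Suppose that $N_1 \subsetneq N_2 \subsetneq \cdots$. Choose pairs $(\mu^j, w^j)$ such that $\ini_{\mu^j, w^j}(N_j) \neq \ini_{\mu^j, w^j}(N_{j+1})$. By Corollary \ref{wqo}, these pairs have an infinite subsequence that is ascending with respect to rigid surjections. For consecutive indices $i < j$ of this subsequence,
\[
\ini_{\mu^i, w^i}(N_i) \subsetneq \ini_{\mu^i, w^i}(N_{i+1}) \subseteq \ini_{\mu^j, w^j}(N_j).
\]
This gives an infinite strictly ascending chain of ideals of $k$, which is impossible.
\end{proof}

\section{Principal subtensors} \label{last}

Properties inherited only by principal subtensors need not be determined in bounded size. For instance, the adjacency matrices of forests form such a property, and every cycle is a minimal obstruction. Corollary \ref{subtensors} says that this cannot happen for properties that are also inherited by mergers. The use of $\FI$-modules in its proof follows \cite{BDR}.

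\begin{proof}[Proof of Corollary \ref{subtensors}]
Take $k = K$. Let $Z(S)$ be the set of tensors on $S$ with the property, and let $I(S)$ be its ideal. By Theorem \ref{radical}, there are finitely many polynomials whose pullbacks along rigid surjections cut out every $Z([m])$. Pulling back does not raise degrees. So there is an integer $\delta$ such that each $Z(S)$ is the zero set of the space $J(S)$ of elements of $I(S)$ of degree at most $\delta$.

The polynomials of degree at most $\delta$ in $A(S)$ form an $\FI$-module generated in degrees at most $d\delta$. The property is invariant under bijections and is inherited by principal subtensors, so $J$ is a submodule (with $J(\emptyset) = 0$). By \cite[Theorem A]{CEFN}, finitely generated $\FI$-modules over a Noetherian ring are Noetherian. Hence $J$ is generated in degrees at most $m$ for some $m$.

If all principal subtensors of $\mu$ on at most $m$ indices have the property, then $J(S)$ vanishes at $\mu$. Thus $\mu \in Z(S)$.
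\end{proof}

\begin{example}
Take $r = 1$, $d \geqslant 2$, and fix $n$. A tensor has \emph{partition rank at most $n$} if it is a sum of $n$ products of two tensors, on complementary nonempty sets of the $d$ slots. Let $Z(S)$ be the Zariski closure of the set of tensors that agree with one of partition rank at most $n$ at all tuples of distinct indices.

Mergers and principal subtensors do not increase partition rank. They also preserve the condition of being supported on tuples with a repeated index. So Corollary \ref{subtensors} applies, over any field: there is an $m$ such that $\mu \in Z(S)$ if and only if all principal subtensors of $\mu$ on at most $m$ indices lie in $Z$.

This family is in general not preserved by linear changes of coordinates, so the theorems on polynomial functors do not apply to it directly. For symmetric matrices, the same argument recovers Draisma's set-theoretic finiteness theorem for the factor analysis model \cite{D1}.
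\end{example}

\end{document}
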